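\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
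\newcommand{\core}{\mathrm{core}}
\newcommand{\tail}{\mathrm{tail}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\title[Failure of monotonicity for Allen--Cahn systems]
{Failure of energy monotonicity for vectorial Allen--Cahn systems in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Allen--Cahn systems with finitely many non-degenerate wells have no general codimension-one monotonicity formula in dimension $n\geq3$, not even up to a multiplicative constant or in the sharp-interface limit. For every $\delta\in(0,1)$ we construct a smooth double-well potential and a sequence of entire solutions with locally bounded energy whose limiting energy in the ball $B_r$ is comparable to $r^{n-2+\delta}$ for small $r$. Thus the exponent $n-2$ of the known weak monotonicity formula is the best one valid for the whole class, and the upper density bound that Bethuel proved in the plane fails in every higher dimension. The construction prescribes an anisotropic stress--energy tensor on a layer of unbounded thickness, encodes the layer in a compact set by means of a hyperbolic toral automorphism, and recovers the potential from Nash's theorem.
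\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open and let $\eps>0$. The Allen--Cahn energy of a map $u:\Omega\to\R^k$ is
\begin{equation}\label{eq:energy}
 \cE_\eps(u;\Omega):=\int_\Omega e_\eps(u)\,dx,
 \qquad e_\eps(u):=\frac\eps2|\nabla u|^2+\frac1\eps V(u),
\end{equation}
where $V\geq0$ vanishes at finitely many points; see Assumption~\ref{assum:V}. We are concerned with how much energy a critical point can place in a small ball.

For $k=1$, Modica's gradient bound \cite{Modica1985} implies that $r^{1-n}\cE_\eps(u;B_r)$ is non-decreasing in $r$ for every bounded entire solution \cite{Modica1989}. This is the \emph{strong monotonicity formula}. Its local and parabolic versions give the density bounds on which the convergence theorems of Hutchinson--Tonegawa \cite{HT2000} and Ilmanen \cite{Ilmanen1993} rest. For vector-valued minimizers, an upper bound of order $r^{n-1}$ follows by comparison, and the limit is described by $\Gamma$-convergence \cite{Baldo1990,FT1989}.

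For general critical points of systems, the gradient bound is false \cite{Smyrnelis2015}. What survives is the \emph{weak monotonicity formula}, with $r^{2-n}$ in place of $r^{1-n}$; see Alikakos \cite{Alikakos2011} and Sourdis \cite{Sourdis2014}. Vortices show that the weak exponent is the right one for the Ginzburg--Landau potential, whose zero set is a circle. With finitely many wells the expected defects are hypersurfaces, and it has been a long-standing question whether the strong exponent can be recovered; see \cite{Alikakos2011}, \cite[Open Problem~2]{Fazly2015} and the introduction of \cite{Bethuel2025}.

Two positive results are closest to ours. For $n=2$ and every potential in the class below, Bethuel \cite{Bethuel2025} proved that the limit of the potential energy obeys the strong formula, and that the limiting energy has locally bounded one-dimensional density. Laux and Takasao \cite{LT2026} recently obtained a strong monotonicity formula for a specially structured multi-phase system. As far as we know, it was open whether the upper density bound holds for general multi-well potentials when $n\geq3$. We show that it does not, and we determine the optimal exponent.

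\subsection{Setting and main results}

Critical points of \eqref{eq:energy} solve
\begin{equation}\label{eq:system}
 \eps^2\Delta u=\nabla V(u),
\end{equation}
and their stress--energy tensor satisfies
\begin{equation}\label{eq:stress}
 \diver T_\eps(u)=0,\qquad
 T_\eps(u):=e_\eps(u)I_n-\eps(\nabla u)^T\nabla u.
\end{equation}
We work in the class of potentials of \cite{Bethuel2025}.

\begin{assum}\label{assum:V}
The function $V:\R^k\to[0,\infty)$ is smooth, and:
\begin{enumerate}[label=$(\arabic*)$]
\item $V^{-1}(0)$ is finite and has at least two points;
\item $D^2V$ is positive definite at each of them;
\item $u\cdot\nabla V(u)\geq c|u|^2$ for some $c>0$ and all large $|u|$.
\end{enumerate}
\end{assum}

Given solutions $u_j$ with $\eps=\eps_j\to0$ and locally bounded energy, we denote by $\nu_\star$ and $\zeta_\star$ the weak-star limits, along a subsequence, of
\[
 \nu_j:=e_{\eps_j}(u_j)\,dx,\qquad \zeta_j:=\eps_j^{-1}V(u_j)\,dx.
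\]

\begin{thm}[Infinite energy density]\label{thm:main}
Let $n\geq3$ and $\delta\in(0,1)$. There are an integer $k$, a potential $V$ satisfying Assumption~\ref{assum:V} with exactly two wells $\sigma_\pm$, numbers $\eps_j\downarrow0$, and smooth, uniformly bounded solutions $u_j:\R^n\to\R^k$ of \eqref{eq:system} with $\eps=\eps_j$, such that the following hold.
\begin{enumerate}[label=$(\arabic*)$]
\item For every $R>0$, $\sup_j\cE_{\eps_j}(u_j;B_R)<\infty$.
\item The maps $u_j$ converge to $\sigma_\pm$ locally uniformly in $\{\pm x_3>0\}$.
\item The limiting energy is $\nu_\star=\theta\,\cH^{n-1}\llcorner\{x_3=0\}$, where, for some $c_0,c_1>0$,
\[
 \theta=c_0+c_1(x_1^2+x_2^2)^{-\frac{1-\delta}2}
 \quad\text{if }0<x_1^2+x_2^2\leq1.
\]
\item There are $c,C>0$ such that
\[
 c\,r^{n-2+\delta}\leq\zeta_\star(B_r)\leq\nu_\star(B_r)\leq Cr^{n-2+\delta}
 \quad\text{for }0<r\leq1.
\]
\end{enumerate}
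\end{thm}

\begin{cor}\label{cor:main}
Let $n\geq3$ and $\mu>n-2$. There is a double-well potential satisfying Assumption~\ref{assum:V} with the following property. For every $C>0$ there are a bounded entire solution of $\Delta u=\nabla V(u)$ and radii $1<r<R$ such that
\[
 r^{-\mu}\cE_1(u;B_r)>C\,R^{-\mu}\cE_1(u;B_R).
\]
The same is true with $\int V(u)$ in place of $\cE_1$.
\end{cor}

The value $\delta=0$ cannot be reached, by the following simple complement.

\begin{prop}\label{prop:upper}
Let $V$ satisfy Assumption~\ref{assum:V} and let $L>0$. There is $\delta_V=\delta_V(V,n,L)>0$ such that, for every sequence of solutions in $\Omega$ with $\eps_j\to0$, $|u_j|\leq L$ and locally bounded energy, one has $2\zeta_\star\geq\delta_V\nu_\star$, and $r^{-(n-2+\delta_V)}\nu_\star(B_r(x))$ is non-decreasing for $0<r<\dist(x,\partial\Omega)$.
\end{prop}

\begin{rem}
We comment on the scope of these statements.
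\begin{enumerate}[label=$(\arabic*)$]
\item The potential in Theorem~\ref{thm:main} depends on $\delta$ but not on $j$. Hence the ratios $r^{1-n}\cE_\eps(u;B_r)$ cannot be bounded in terms of $V$ and an upper bound for $\cE_\eps(u;B_1)$. The same obstruction applies to the parabolic system, of which the $u_j$ are static solutions.
\item By \cite{Bethuel2025}, the condition $n\geq3$ in Theorem~\ref{thm:main} is necessary.
\item The target dimension is large and the potential is built with cutoff functions. We make no claim about small $k$, analytic potentials, or stable solutions.
\end{enumerate}
\end{rem}

\subsection{Difficulties and strategies}

It suffices to treat $n=3$. We construct the stress first, the solution next, and the potential last. This order, and the use of Nash's theorem \cite{Nash1956} to pass from the stress to the solution, are due to Tao \cite{Tao2016,Tao2017}, who applied them to wave systems and to potential well dynamics. Here we face three further difficulties. The energy per unit area has to be unbounded although the solutions have bounded range. The solutions must approach non-degenerate wells. Finally, one smooth potential has to serve for infinitely many values of $\eps$. There are four steps.

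\smallskip\noindent\emph{1. An anisotropic planar stress.}
Write $\Pi:=y\otimes y/|y|^2$ and $\Pi^\perp:=I_2-\Pi$ for $y\in\R^2\setminus\{0\}$. The field
\begin{equation}\label{eq:planar-stress}
 |y|^{\delta-1}(\Pi+\delta\Pi^\perp)
\end{equation}
is positive definite and divergence-free. A layer can carry such a stress if it oscillates at scale $\eps$ in tangential directions. Tangential oscillations are known to occur in systems, as the pseudo-profiles of \cite{BLO2026} show. We use a layer $\{|x_3|<\eps h(y)\}$ with $h\sim|y|^{\delta-1}$, modulated by two phases $\Theta(y)/\eps$.

\smallskip\noindent\emph{2. A compact model.}
The equation allows the thickness to vary only together with the wave vectors $D\Theta$, and both become unbounded as $y\to0$. We let the phases run along an eigendirection of a hyperbolic toral automorphism, and we use $\log h$ as the height in its mapping torus. Each turn around the mapping torus then rescales the wave vectors, and all the layers fit into one compact set.

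\smallskip\noindent\emph{3. Exact balance.}
Outside the layer we use exact decaying solutions of a linear system. Inside, all errors in the stationary identity are removed by integration in $x_3$. This is possible because the averaged equations hold exactly.

\smallskip\noindent\emph{4. A single potential.}
The $j$th layer is placed in the level set $\{\lambda=1/j\}$ of an auxiliary coordinate. If $\eps_j\to0$ fast enough, all the corrections combine into smooth tensors on one manifold. They are then realized by one embedding and one potential.

\subsection{Organization of this paper}
Section~\ref{sec:prelim} contains the general tools. Section~\ref{sec:model} carries out the first two steps and Section~\ref{sec:balance} the third. In Section~\ref{sec:proof} we construct the potential and prove the three statements above.

\subsection{Notations and conventions}
Manifolds have no boundary, and all maps and tensors on them are smooth. We write $\cL_X$ for the Lie derivative and $g_U:=dU\cdot dU$ for the tensor induced by a map $U$ into a Euclidean space. Spheres and the balls $B_r$ are centred at the origin. Repeated indices $a,i,l$ are summed over $\{1,2\}$ unless another range is displayed. A tensor on $\cY\times\R$ is \emph{decaying} if it and all its derivatives decay exponentially in the last variable, locally uniformly on $\cY$. Norms on relatively compact sets refer to a fixed background metric.

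\section{Preliminaries}\label{sec:prelim}

We first rewrite \eqref{eq:stress} on an arbitrary manifold. We then record how to realize a metric by a map, and how to correct an error in the identity.

\subsection{The stationary identity on a manifold}

Let $X=(X_1,X_2,X_3)$ be vector fields on a manifold, and put $\Delta_X:=\sum_{i=1}^3X_i^2$. For a symmetric $2$-tensor $g$ and a function $e$, define the $1$-form
\[
 \cR_X(g,e):=\sum_{i=1}^3\cL_{X_i}\big(g(X_i,\cdot)\big)-de.
\]
It is linear in $(g,e)$ and unchanged when $X_3$ is replaced by $-X_3$. It commutes with pullback to a submanifold to which the $X_i$ are tangent. The Leibniz rule gives
\begin{equation}\label{eq:R-map}
 \cR_X(g_U,e)=\Delta_XU\cdot dU-dv,
 \qquad v:=e-\frac12\sum_{i=1}^3|X_iU|^2.
\end{equation}
For the coordinate fields of $\R^3$, the equation $\cR_X(g,e)=0$ says that $eI_3-g$ is divergence-free. Its analogue for a single vector field is the exactness condition on adapted $1$-forms in \cite{Tao2017}.

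\subsection{Maps with prescribed metric}

By Nash's theorem \cite{Nash1956}, every smooth Riemannian manifold has a smooth isometric immersion into some $\R^N$. Composing with
\[
 x\mapsto\rho N^{-1/2}\big(\exp(\sqrt{-1}\,N^{1/2}x_m/\rho)\big)_{m=1}^N,
\]
we obtain an isometric immersion $G$ into a sphere of any prescribed radius $\rho$. For any map $G$ into that sphere and any function $b$,
\begin{equation}\label{eq:cone}
 g_{bG}=b^2g_G+\rho^2\,db^2.
\end{equation}

A map is \emph{free} at a point if its distinct partial derivatives of orders one and two are linearly independent there. We call it \emph{ample} if, at every point, each $2$-jet of a real function is the $2$-jet of a linear combination of its components. Ample maps are free, and they remain ample after multiplication by a positive function. Every manifold has an ample embedding into a unit sphere: embed it in $\R^N$, take all monomials of degree at most two, and divide by the norm.

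The next lemma is a form of the local perturbation theorem for free maps \cite{Nash1956,Gunther1989}. Since we allow extra components, it has a short proof.

\begin{lem}\label{lem:perturb}
Let $O$ be a relatively compact open set, let $U^0$ be free on $\overline O$, let $C_0\subset O$ be compact, and let $\tau>0$. There is $\tau'>0$ with the following property. If $\gamma$ is a symmetric $2$-tensor supported in $C_0$ and
\[
 \|U-U^0\|_{C^3(\overline O)}+\|\gamma\|_{C^1}<\tau',
\]
then there are maps $U',U''$, compactly supported in $O$, such that $\|U'\|_{C^1}<\tau$ and $\widetilde U:=(U+U',U'')$ satisfies $g_{\widetilde U}=g_U+\gamma$.
\end{lem}

\begin{proof}
For small $\tau'$ the map $U$ is free on $\overline O$. Given a symmetric tensor $\gamma_1$, let $E(\gamma_1)$ be the pointwise least-norm solution of
\[
 E\cdot dU=0,\qquad -2E\cdot\nabla^2U=\gamma_1.
\]
This is a linear bundle map, bounded in $C^1$ independently of $U$, and
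\[
 g_{U+E(\gamma_1)}=g_U+\gamma_1+g_{E(\gamma_1)}.
\]
Fix a Riemannian metric $g_0$ and $b\in C_c^\infty(O)$ with $b=1$ on $C_0$. For small $\rho>0$ and $\tau'\leq\rho^2$, set
\[
 \gamma_2:=\gamma-\rho^2(b^2g_0+16\,db^2),\qquad U':=b^6E(\gamma_2).
\]
Then $\|U'\|_{C^1}\leq C\rho^2$, and $g_{U'}=b^{10}g_1$ with $g_1$ smooth and $|g_1|\leq C\rho^4$. Thus $\rho^2g_0-b^2g_1$ is a Riemannian metric on $O$ when $\rho$ is small. Let $G$ immerse it isometrically into a sphere of radius $\rho$, and put $U'':=b^4G$. By \eqref{eq:cone},
\[
 g_{\widetilde U}=g_U+b^6\gamma_2+b^{10}g_1
 +b^8(\rho^2g_0-b^2g_1)+16\rho^2b^6db^2=g_U+\gamma.\qedhere
\]
\end{proof}

\subsection{Correction by vertical integration}

Consider a product $\cY\times\R$ with last coordinate $z$. Suppose that $X_3=\partial_z$ and that $X_1,X_2$ are vector fields on $\cY$. Decompose
\[
 g=g'+\beta\otimes dz+dz\otimes\beta+c\,dz^2,
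\]
where $g'$, $\beta$, $c$ are tensors on $\cY$ depending on $z$. We call $g'$ the \emph{horizontal part} and $\beta$ the \emph{mixed part} of $g$. Put
\[
 \cR'(g',e):=\cL_{X_i}\big(g'(X_i,\cdot)\big)-d_\cY e,
 \qquad \diver_X\beta:=X_i\big(\beta(X_i)\big).
\]
Then $\cR_X(g,e)=\omega'+\omega''dz$, where
\begin{equation}\label{eq:split}
 \omega'=\cR'(g',e)+\partial_z\beta,\qquad
 \omega''=\diver_X\beta+\partial_z(c-e).
\end{equation}

\begin{lem}\label{lem:vertical}
Let $(g,e)$ be decaying, and let $\cR_X(g,e)$ be supported in a strip $\{z_-\leq z\leq z_+\}$, where $z_\pm$ are smooth functions on $\cY$. Assume that
\begin{equation}\label{eq:moment-hyp}
 \cR'\Big(\int z^qg'\,dz,\int z^qe\,dz\Big)=0\qquad(q=0,1).
\end{equation}
Then there is a symmetric tensor $\gamma$, with zero horizontal part and supported in the same strip, such that $\cR_X(g+\gamma,e)=0$. It is given by \eqref{eq:vertical-formula} below.
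\end{lem}

\begin{proof}
Set $\gamma:=\beta_1\otimes dz+dz\otimes\beta_1+c_1dz^2$, where
\begin{equation}\label{eq:vertical-formula}
 \beta_1:=\int_z^\infty\omega',\qquad
 c_1:=\int_z^\infty(\omega''+\diver_X\beta_1).
\end{equation}
By \eqref{eq:split}, $\cR_X(g+\gamma,e)=0$, and $\gamma$ vanishes above the strip. The case $q=0$ of \eqref{eq:moment-hyp} gives $\int\omega'\,dz=0$, so $\beta_1$ also vanishes below it. The case $q=1$ gives
\[
 \int\beta_1\,dz=\int z\omega'\,dz=-\int\beta\,dz.
\]
Hence $\int(\omega''+\diver_X\beta_1)\,dz=0$, and $c_1$ vanishes below the strip.
\end{proof}

\section{A compact model for a thickening interface}\label{sec:model}

Fix $\delta\in(0,1)$ and set $\alpha:=1-\delta$. Choose positive integers $p_1,p_2$ such that $p:=p_1/p_2\in(1,1/\alpha)$, and put
\[
 \Lambda:=\frac{3+\sqrt5}2,\qquad \ell:=p_2\log\Lambda,\qquad
 r_j:=e^{-j\ell/\alpha}<\frac12\quad(j\geq1).
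\]

\subsection{Planar phases and currents}

\begin{defn}
A smooth triple $(\Theta,J,h)$ on an open subset of $\R^2$, with values in $\R^2\times\R^{2\times2}\times(0,\infty)$, is \emph{admissible} if
\begin{equation}\label{eq:planar}
 \partial_iJ_{ai}=0,\qquad dh=J_{ai}\,d(\partial_i\Theta_a),
\end{equation}
and the matrix $B:=h^{-1}J^TD\Theta$ is symmetric and positive definite with $\tr B<1$. Here $(D\Theta)_{ai}=\partial_i\Theta_a$. We also set $K:=h^{-p}D\Theta$, which is invertible.
\end{defn}

With $s=\log h$, the second equation in \eqref{eq:planar} says that the form
\begin{equation}\label{eq:omega0}
 \omega_0:=\tr(BK^{-1}dK)+(p\tr B-1)\,ds
\end{equation}
pulls back to zero under $y\mapsto(K,B,s)$. Write $\T:=\R^2/8\Z^2$, and represent its points in $[-4,4]^2$.

\begin{lem}\label{lem:planar}
There are admissible triples $(\Theta_j,J_j,h_j)$ and $(\Theta_\circ,J_\circ,h_\circ)$ on $\R^2$, and $(\Theta_\star,J_\star,h_\star)$ on $\R^2\setminus8\Z^2$, with the following properties.
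\begin{enumerate}[label=$(\arabic*)$]
\item The fields $(D\Theta_j,J_j,h_j)$ and $(D\Theta_\star,J_\star,h_\star)$ are $8\Z^2$-periodic, and they agree on $\{y\in\T:|y|\geq r_j\}$.
\item One has $h_j\geq11$ and $h_j\to h_\star$ in $L^1(\T)$. For $0<|y|\leq1$, $h_\star$ is a positive multiple of $|y|^{-\alpha}$.
\item For $|y|\leq1$, $(K_j,B_j,\log h_j)(y)=(K_\circ,B_\circ,j\ell+\log h_\circ)(y/r_j)$.
\item For $r_j\leq|y|\leq1$, the pair $(K_j,B_j)$ lies on a fixed embedded circle $\mathcal C$, along which $\tr B=1/p$ and $\tr(BK^{-1}dK)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
With $r=|y|$, consider
\[
 \Theta=f(r)\frac yr,\qquad J=A(r)\Pi+\widetilde A(r)\Pi^\perp,\qquad
 h=Af'+\widetilde A\,\frac fr+W(r).
\]
Then $D\Theta=f'\Pi+(f/r)\Pi^\perp$, and \eqref{eq:planar} becomes
\begin{equation}\label{eq:radial}
 \widetilde A=(rA)',\qquad W'=-A'f'-\widetilde A'\,\frac fr.
\end{equation}
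A solution is admissible whenever $f,f',A,\widetilde A,W$ are positive.

Put $d_1:=1-\alpha p$ and $d_2:=\alpha(p-1)$. These numbers are positive and their sum is $\delta$. We start from the homogeneous solution
\begin{equation}\label{eq:homogeneous}
 f=r^{d_1},\quad A=r^{d_2},\quad W=(p-1)(1+\delta)r^{-\alpha},\quad
 h=p(1+\delta)r^{-\alpha}.
\end{equation}
Here $\Theta$ is the radial stretching familiar from Meyers' example \cite{Meyers1963}, and $h(I_2-B)$ is a multiple of \eqref{eq:planar-stress}. We have $\tr B=1/p$. Both $K$ and $B$ are constant linear combinations of $\Pi$ and $\Pi^\perp$, and $K$ has distinct eigenvalues. They therefore trace out an embedded circle $\mathcal C$. In the polar frame $BK^{-1}$ is diagonal and $dK$ is off-diagonal, so $\tr(BK^{-1}dK)=0$.

To obtain the triple with index $\circ$, we change \eqref{eq:homogeneous} only for $r<1$. Choose $f$ with $f'>0$ and proportional to $r$ near $0$. Choose $\widetilde A$ positive, non-decreasing and constant near $0$, with $\int_0^1\widetilde A=1$. This is possible because $\widetilde A(1)=1+d_2>1$. Then $A:=r^{-1}\int_0^r\widetilde A$ is non-decreasing and is unchanged for $r\geq1$. Solving \eqref{eq:radial} inward from $r=1$ gives $W\geq W(1)>0$, and the triple is smooth at the origin.

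To obtain the triple with index $\star$, we change \eqref{eq:homogeneous} only for $r>1$. Multiply $A'$ by a cutoff that decreases from $1$ to $0$ on $[1,1+\tau]$. There $0\leq A'\leq1$ and $A''\leq0$, so $\widetilde A>0$ and $\widetilde A'\leq2$. Hence $W'$ is bounded below independently of $\tau$, and $W$ stays positive if $\tau<1$ is small. For $r\geq1+\tau$, the functions $A=\widetilde A$ and $W$ are constant, whatever $f$ is. We change $f$ for $r>2$, keeping $f'>0$, so that $f=r$ for $r\geq3$. We then extend $\Theta-y$, $J$ and $h$ periodically.

Finally, in the unit disc and its translates, replace this triple by
\[
 \big(r_j^{d_1}\Theta_\circ,\ r_j^{d_2}J_\circ,\ r_j^{-\alpha}h_\circ\big)(y/r_j),
\]
again keeping $\Theta-y$ periodic. This rescaling preserves admissibility and fixes \eqref{eq:homogeneous}. It leaves $K$ and $B$ unchanged, since $\alpha p+d_1=1$. Thus (1), (3) and (4) hold. The functions $h_j$ have a common positive lower bound, and $h_j\leq C|y|^{-\alpha}$ in the unit disc. Multiplying every $J$ and $h$ by one large constant gives (2).
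\end{proof}

\subsection{The model manifold}

The matrix $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has eigenvalues $\Lambda^{\pm1}$. Its eigenvectors $\mathbf e_\pm$ have irrational slopes, and we normalize them by
\begin{equation}\label{eq:homoclinic}
 \mathbf e_++\mathbf e_-=(1,0)\in\Z^2.
\end{equation}
Let $\cS$ be the compact quotient of $(\R^2/\Z^2)^3\times\R$ by
\[
 (\varphi_1,\varphi_2,\varphi_3,s)\mapsto
 (\mathsf A^{p_1}\varphi_1,\mathsf A^{p_1}\varphi_2,\mathsf A^{-p_2}\varphi_3,s+\ell).
\]
We use the local coordinates $\varphi_m=\psi_m\mathbf e_++\psi_m'\mathbf e_-$, $m=1,2,3$. The fields $e^{ps}\partial_{\psi_a}$, $e^{-s}\partial_{\psi_3}$ and the forms $e^{-ps}d\psi_a$, $e^sd\psi_3$, $ds$ descend to $\cS$.

Let $\mathcal Q$ be the manifold of tuples $(\lambda,y,K,B,w)$, where $\lambda\in\R$, $y\in\T$, $K\in GL_2(\R)$, $w\in\R^3$, and $B$ is symmetric and positive definite with $\tr B<1$. Define
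\[
 \cM:=\mathcal Q\times\cS\times\{(\xi_+,\xi_-)\in\R^2:|\xi_+\xi_-|<e^{-20}\}.
\]
For a parameter $\eta>0$, to be fixed in Section~\ref{subsec:tails}, consider the complete commuting fields
\begin{equation}\label{eq:fields}
 X_i:=\eta K_{ai}e^{ps}\partial_{\psi_a}\quad(i=1,2),\qquad
 X_3:=e^{-s}\partial_{\psi_3}+\xi_+\partial_{\xi_+}-\xi_-\partial_{\xi_-}.
\end{equation}
Put $t:=\log\max\{\xi_+,\xi_-,e^{-9}\}$. The open sets $\cM_\pm:=\{\xi_\pm>e^{-9}\}$ are disjoint. On them $t=\log\xi_\pm$, $X_1t=X_2t=0$ and $X_3t=\pm1$. A smooth function of $t$ that is constant for $t\leq-8$ is smooth on $\cM$.

Let $\cY:=\T\times(\R^2/\Z^2)^2$ and $Z:=\cY\times\R$. Fix a smooth cutoff $b_\circ$ on $\R^2$, supported in $\{|y|<2\}$ and equal to $1$ for $|y|\leq1$. Set $w_j(y):=b_\circ(y/r_j)\,(1,y/r_j)$. Define $\iota_j:Z\to\cM$ by
\[
 \iota_j(y,\varphi_1,\varphi_2,z):=
 \Big(\big(\tfrac1j,y,K_j,B_j,w_j\big),\
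 \big[\varphi_1,\varphi_2,\tfrac z{h_j}\mathbf e_+,\log h_j\big],\
 \big(e^{z-h_j},e^{-z-h_j}\big)\Big).
\]
This is a proper embedding: one recovers $y$, then $z$, and then $\varphi_1,\varphi_2$. The fields \eqref{eq:fields} are tangent to its image, on which
\begin{equation}\label{eq:fields-Z}
 X_i=\eta\,\partial_i\Theta_{j,a}\,\partial_{\psi_a},\qquad X_3=\partial_z,\qquad
 t=\max\{|z|-h_j,-9\}.
\end{equation}
Let $\cK$ be the closure of $\bigcup_j\iota_j(Z)$, and let $\cK_T:=\cK\cap\{t\leq T\}$. By Lemma~\ref{lem:planar}, the pairs $(K_j,B_j)$ range over one compact set of allowed matrices, and $e^{-2h_j}\leq e^{-22}$. Hence \emph{each $\cK_T$ is compact}.

\subsection{Removable forms}

The submanifolds $\iota_j(Z)$ accumulate, so identities that hold on each of them separately do not suffice to produce a smooth potential. We need the following stronger property.

\begin{defn}
A $1$-form $\omega$ on $\cM$ is \emph{removable} if there is $\phi\in C^\infty(\cM)$ such that $\phi=0$ and $d\phi=\omega$ at every point of $\cK$.
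\end{defn}

Removable forms make up a $C^\infty(\cM)$-module, and they pull back to zero under each $\iota_j$. By a partition of unity, removability is a local property. It holds if, near each point of $\cK$, the set $\bigcup_j\iota_j(Z)$ lies in a submanifold through that point on which $\omega$ pulls back to zero. Indeed, if the submanifold is $\{x''=0\}$ in coordinates $(x',x'')$, take $\phi(x',x''):=\omega_{(x',0)}(0,x'')$.

On $\cM_\pm$ define
\[
 \omega_\pm:=e^sd(\psi_3\mp te^{-s})=e^sd\psi_3\mp(dt-t\,ds).
\]
These forms annihilate $X_1,X_2,X_3$, and $\cL_{X_3}\omega_\pm=0$.

\begin{lem}\label{lem:removable}
The form $\omega_0$ in \eqref{eq:omega0} is removable. So is $b(t)\omega_\pm$, extended by zero outside $\cM_\pm$, for every $b\in C_c^\infty((-8,\infty))$.
\end{lem}

\begin{proof}
Fix a point of $\cK$. For $\omega_0$ we use the following submanifolds, where $s$ is read modulo $\ell$.
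\begin{itemize}
\item If $\lambda=1/j$, use $\iota_j(Z)$.
\item If $\lambda=0$ and $y\neq0$, only large $j$ occur nearby. By Lemma~\ref{lem:planar}(1), we can use $\{(K,B,s)=(K_\star,B_\star,\log h_\star)(y)\}$.
\item If $\lambda=0$, $y=0$ and $w=(w_0,w')\neq0$, then $w_0\neq0$, because $|w'|\leq2|w_0|$ on $\cK$. By Lemma~\ref{lem:planar}(3), we can use $\{(K,B,s)=(K_\circ,B_\circ,\log h_\circ)(w'/w_0)\}$.
\item If $\lambda=0$, $y=0$ and $w=0$, nearby points of $\iota_j(Z)$ satisfy $r_j<|y|<1$. Use $\{(K,B)\in\mathcal C\}$.
\end{itemize}
The pullback of $\omega_0$ vanishes by admissibility in the first three cases, and by Lemma~\ref{lem:planar}(4) in the last.

The set $\{\varphi_3=ce^s\mathbf e_-:\ |c|<1\}$ descends to an embedded submanifold $\mathcal W\subset\cS$, on which $d\psi_3=0$. The form $\omega_\pm$ is the pullback of $e^sd\psi_3$ under the submersion
\[
 \cM_\pm\to\cS,\qquad P\mapsto[\varphi_1,\varphi_2,\varphi_3\mp te^{-s}\mathbf e_+,s].
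\]
On $\iota_j(Z)\cap\cM_\pm$ we have $z\mp t=\pm h_j$. The third entry is therefore $\pm\mathbf e_+$, which equals $\mp\mathbf e_-$ modulo $\Z^2$ by \eqref{eq:homoclinic}. Thus the image lies in the compact part $\{|c|\leq1/11\}$ of $\mathcal W$. The preimage of $\mathcal W$ is the required submanifold.
\end{proof}

\section{Exact balance across the layer}\label{sec:balance}

We first solve the stationary identity on $\cM$, up to a removable form, with $y$ frozen along the vector fields. We then restore the slow dependence on $y$.

\subsection{The core}

Choose a smooth function $\chi$ on $\R$ with $\chi=1$ on $(-\infty,-1]$, $\chi>0$ on $(-\infty,1)$, $\chi=0$ on $[1,\infty)$, and $\int_{-1}^1\chi^2=1$. We require $\chi^2=(1-t)^{-2}e^{-1/(1-t)}$ for $t<1$ close to $1$. Then
\[
 \int_t^\infty\chi^2=\chi(t)^2\varpi(t)
\]
for a smooth function $\varpi$ that equals $-t$ for $t\leq-1$ and $(1-t)^2$ near $[1,\infty)$. Let $\varkappa$ be smooth, equal to $1$ for $t\leq-3$ and to $0$ for $t\geq-2$. Define $\vartheta^i:=\eta^{-1}(K^{-1})_{ia}e^{-ps}d\psi_a$ for $i=1,2$, and
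\[
 \vartheta^3:=\begin{cases}
 e^sd\psi_3&\text{on }\{t<-3\},\\
 \pm(dt+\varpi(t)\,ds)+\varkappa(t)\,\omega_\pm&\text{on }\cM_\pm.
 \end{cases}
\]
The two expressions agree on the overlap, and $\vartheta^i(X_l)=\delta_{il}$ for $1\leq i,l\leq3$. Let $g_\perp$ be the background metric composed in both arguments with the projection $Y\mapsto Y-\sum_{i=1}^3\vartheta^i(Y)X_i$. Then
\[
 \widehat g:=B_{il}\,\vartheta^i\otimes\vartheta^l+\vartheta^3\otimes\vartheta^3+g_\perp
\]
is a Riemannian metric. With $\chi=\chi(t)$, set
\[
 g_\core:=\chi^2\widehat g+2\,d\chi\otimes d\chi,\qquad e_\core:=\chi^2+2\chi'^2.
\]

\begin{lem}\label{lem:core}
The form $\cR_X(g_\core,e_\core)$ is removable, and
\begin{equation}\label{eq:v-core}
 e_\core-\frac12\sum_{i=1}^3g_\core(X_i,X_i)=\frac12\chi^2(1-\tr B)+\chi'^2.
\end{equation}
\end{lem}

\begin{proof}
The functions $K,B,s,t$ are constant along $X_1,X_2$, so
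\[
 \cL_{X_i}(\chi^2B_{il}\vartheta^l)
 =\chi^2B_{il}(K^{-1})_{la}e^{-ps}\,d(K_{ai}e^{ps})=\chi^2(\omega_0+ds).
\]
Since $(\chi^2\varpi)'=-\chi^2$, on $\cM_\pm$ we have
\[
 \cL_{X_3}\big(g_\core(X_3,\cdot)\big)
 =\cL_{X_3}(\chi^2\vartheta^3\pm2\chi'^2dt)
 =de_\core-\chi^2ds\pm\varkappa'\omega_\pm.
\]
On $\{t<-3\}$ the left side is $\cL_{X_3}(e^sd\psi_3)=-ds$, in agreement with this formula. Hence $\cR_X(g_\core,e_\core)=\chi^2\omega_0\pm\varkappa'\omega_\pm$, and Lemma~\ref{lem:removable} applies. Identity \eqref{eq:v-core} is immediate.
\end{proof}

\subsection{Linear tails}\label{subsec:tails}

The flow of $\pm X_3$ identifies $\{\xi_\pm>0\}$ with $\cP_\pm\times\R$, where $\cP_\pm:=\{\xi_\pm=1\}$. In this subsection $t$ denotes the second coordinate $\log\xi_\pm$ on the whole product. Then $\pm X_3=\partial_t$, and $X_1,X_2$ are fields on $\cP_\pm$.

Fix ample embeddings $\Psi^\pm$ of $\cP_\pm$ into unit spheres. Let $H$ be smooth, equal to $0$ for $t\leq-4$ and to $1$ for $t\geq-3$. For $m=1,2,3$, put $f_m:=H(t)e^{-mt}$ and $S_m^\pm:=(m^2f_m-f_m'')\Psi^\pm$. Define
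\begin{equation}\label{eq:tails}
 F_m^\pm(P):=H(t+1)\int_{\R^3}\frac{e^{-m|x|}}{4\pi|x|}\,
 S_m^\pm\big(\exp(x_1X_1+x_2X_2+x_3X_3)P\big)\,dx.
\end{equation}
The source $S^\pm_m$ is supported in $\{-4\leq t\leq-3\}$. The flows of $X_1,X_2$ are translations on tori, and their derivatives grow at most polynomially in $x$, locally uniformly in $P$. Thus $F_m^\pm$ is smooth and decaying. On each orbit, the integral is convolution with the fundamental solution of $m^2-\Delta$. Therefore
\begin{equation}\label{eq:linear}
 \Delta_XF_m^\pm=m^2F_m^\pm\qquad\text{for }t\geq-3.
\end{equation}

As $\eta\to0$, $F_m^\pm\to f_m\Psi^\pm$ in $C^\infty_{\mathrm{loc}}$. For $t>-3$, the limit of $F^\pm:=(F_1^\pm,F_2^\pm,F_3^\pm)$ is thus $(e^{-t}\Psi^\pm,e^{-2t}\Psi^\pm,e^{-3t}\Psi^\pm)$. This is an embedding, and it is ample because the three exponentials span all $2$-jets in $t$. Its norm
\[
 N(t):=(e^{-2t}+e^{-4t}+e^{-6t})^{1/2}
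\]
satisfies $2N(t+1)<N(t)$. Neither $\cK$ nor the product structure depends on $\eta$. We can therefore \emph{fix $\eta>0$} so small that
\begin{equation}\label{eq:tail-embedding}
 F^\pm\text{ is a free embedding and }\tfrac12N(t)<|F^\pm|<2N(t)
\end{equation}
on a neighborhood of the compact set $\cK\cap\cM_\pm\cap\{-2\leq t\leq8\}$.

Extend $F^\pm$ by zero to $\cM$, and set
\begin{equation}\label{eq:eF}
 F:=(F^+,F^-),\qquad
 e_F:=\frac12\sum_{i=1}^3|X_iF|^2+\frac12\sum_{m,\pm}m^2|F_m^\pm|^2.
\end{equation}
Fix $\kappa_0,\kappa_1,\kappa_2\in C_c^\infty((-7,-6))$ with $\int t^q\kappa_{q'}\,dt=\delta_{qq'}$ for $0\leq q,q'\leq2$.

\begin{lem}\label{lem:tail}
There is a pair $(g_\tail,e_\tail)$ on $\cM$ with $\cR_X(g_\tail,e_\tail)=0$ that vanishes for $t\leq-7$ and equals $(g_F,e_F)$ for $t\geq-3$. On each of $\cM_\pm$, the function $e_\tail$ and the horizontal and mixed parts of $g_\tail$ have vanishing moments of orders $0$ and $1$ in $t$.
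\end{lem}

\begin{proof}
Work on $\cP_\pm\times\R$ with the part $(g,e)$ of $(g_F,e_F)$ that comes from $F^\pm$. By \eqref{eq:R-map} and \eqref{eq:linear}, $\cR_X(g,e)=0$ for $t\geq-3$. Subtract from $(g,e)$ the pair
\[
 \sum_{q=0}^2\kappa_q(t)\Big(\int t^qg'\,dt,\ \int t^qe\,dt\Big).
\]
The horizontal part and the function now have vanishing moments of orders $0,1,2$. Apply Lemma~\ref{lem:vertical} in the strip $\{-7\leq t\leq-3\}$; this does not change those moments. By \eqref{eq:split}, the resulting pair satisfies $\partial_t\beta=-\cR'(g',e)$. Multiplying by $t$ and by $t^2$ and integrating, we get $\int\beta\,dt=\int t\beta\,dt=0$. Finally, extend the two pairs by zero and add them.
\end{proof}

\subsection{The frozen map}

For $\rho\in(0,1)$, put
\[
 (g^0,e^0):=(g_\core,e_\core)+\rho^2(g_\tail,e_\tail).
\]
Let $\Phi$ be an ample embedding of $\cM$ into a unit sphere. \emph{Fix $\rho$} so small that
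\[
 \check g:=\widehat g+\rho^2(g_\tail-g_F-g_\Phi)
\]
is Riemannian near $\cK_8$, and that
\[
 v^0:=e^0-\frac12\sum_{i=1}^3g^0(X_i,X_i)
\]
is positive on $\cK_{-2}$. The latter is possible by \eqref{eq:v-core}. On a neighborhood of $\cK_8$, let $G$ be an isometric immersion of $\check g$ into a sphere of radius $\sqrt{1-\rho^2}$. Let $\varsigma:=\pm(1-\chi)$ on $\cM_\pm$ and $\varsigma:=0$ elsewhere. Define
\begin{equation}\label{eq:U0}
 U^0:=(\varsigma,\ \rho F,\ \rho\chi\Phi,\ \chi G),\qquad \sigma_\pm:=(\pm1,0,0,0).
\end{equation}
Let $Q_\pm$ be the quadratic function with minimum $0$ at $\sigma_\pm$ whose Hessian is diagonal, with entries $m^2$ on the components occupied by $\rho F^+_m,\rho F^-_m$, and $1$ on all others.

\begin{prop}\label{prop:frozen}
There is a relatively compact open set $O\supset\cK_8$ such that $U^0$ is a free embedding near $\overline O$, with $g_{U^0}=g^0$. The form $\cR_X(g^0,e^0)$ is removable, and $v^0>0$ on $\cK_8$. If $g'$ is the horizontal part of $\iota_j^*g^0$ on $\cY\times\R$, then, for $q=0,1$ and $i=1,2$,
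\begin{equation}\label{eq:moments}
 \int z^qg'(X_i,\cdot)\,dz=\delta_{q0}\Gamma_i,\qquad
 \int z^q\iota_j^*e^0\,dz=\delta_{q0}(2h_j+c_0),
\end{equation}
where $c_0:=4\int\chi'^2$ and $\Gamma_i:=2h_j(B_j)_{il}\vartheta^l=2\eta^{-1}(J_j)_{ai}\,d\psi_a$.
\end{prop}

\begin{proof}
The map $(\rho\Phi,G)$ has norm one, and $\chi=1$ on the support of $g_\tail-g_F$. Hence \eqref{eq:cone} gives $g_{U^0}=g^0$. On $\{t<1\}$ the component $\chi\Phi$ is ample, and it separates each point of this set from all other points of $\cM$. On $\cK_8\cap\{t\geq1\}$ we use $\varsigma$ and \eqref{eq:tail-embedding}. So $U^0$ is free and injective on the compact set $\cK_8$, and therefore a free embedding near it.

Removability follows from Lemmas~\ref{lem:core} and~\ref{lem:tail}. On $\cK_8\cap\{t\geq-2\}$ we have $v^0\geq\frac12\rho^2|F|^2>0$.

On $Z$, both $e_\core$ and $\chi^2$ are even in $z$, and $\int\chi^2\,dz=2h_j$. Thus the core contributes the right sides of \eqref{eq:moments}. In the coordinates of $\cP_\pm\times\R$, the map $\iota_j$ has the form $(P,z)\mapsto(\pi_\pm(P),\pm z-h_j)$. If $g'_\tail$ and $\beta_\tail$ are the horizontal and mixed parts of $g_\tail$ there, the corresponding contribution to $g'(X_i,\cdot)$ is
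\[
 \pi_\pm^*\big(g_\tail'(X_i,\cdot)\big)-\beta_\tail(X_i)\,dh_j.
\]
By Lemma~\ref{lem:tail}, its moments of orders $0$ and $1$ vanish, as do those of $e_\tail$.
\end{proof}

\subsection{Restoring the slow variables}

Fix $j$, identify $Z$ with $\iota_j(Z)$, and omit the index $j$ from $\Theta,J,h$. The map $U^0$ extends to all of $Z$ as $(\varsigma,\rho F,0,0)$ for $t\geq1$. For $\eps\in[0,1]$, consider on $Z$ the commuting fields
\[
 X_i^\eps:=\eta\,\partial_i\Theta_a\,\partial_{\psi_a}+\eps\partial_{y_i}\quad(i=1,2),
 \qquad X_3^\eps:=\partial_z.
\]

\begin{prop}\label{prop:exact}
There are maps $U_j^\eps$, symmetric tensors $\gamma_j^\eps$ and functions $e_j^\eps$ on $Z$ with the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item $\cR_{X^\eps}(g_{U_j^\eps}+\gamma_j^\eps,e_j^\eps)=0$, and $\gamma_j^\eps$ is supported in $\{t\leq1\}$.
\item $(U_j^\eps,\gamma_j^\eps,e_j^\eps)\to(U^0,0,e^0)$ in $C^\infty_{\mathrm{loc}}(Z)$ as $\eps\to0$.
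\item $\int e_j^\eps\,dz=2h_j+c_0$ everywhere on $\cY$.
\item On $\{\pm z\geq h_j+1\}$, the first component of $U^\eps_j$ is $\pm1$, and
\[
 \Delta_{X^\eps}U_j^\eps=\nabla Q_\pm(U_j^\eps),\qquad
 e_j^\eps=\frac12\sum_{i=1}^3|X_i^\eps U_j^\eps|^2+Q_\pm(U_j^\eps).
\]
On this set $|U_j^\eps-\sigma_\pm|+e_j^\eps\leq C_je^{-|z|/2}$, with $C_j$ independent of $\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the tails.}
The flow of $X^\eps$ at $x=(x',x_3)$ sends $(y,z)$ to $(y+\eps x',z+x_3)$ and adds
\[
 \eta\Big(\int_0^1x'\cdot\nabla\Theta_a(y+\tau\eps x')\,d\tau\Big)\mathbf e_+
\]
to $\varphi_a$. It is smooth in $\eps\in[0,1]$, and all its derivatives grow at most polynomially in $x$. Define $F^\eps$ and $e_{F^\eps}$ on $Z$ by \eqref{eq:tails} and \eqref{eq:eF}, with the same sources and cutoffs but with $X^\eps$ in place of $X$. The sources have compact support in $Z$. Hence each derivative of $F^\eps$ is $O(e^{-|z|/2})$ uniformly in $\eps$, and $F^\eps\to F$ smoothly.

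Let $U_j^\eps$ be \eqref{eq:U0} with $F$ replaced by $F^\eps$, and put
\[
 g:=g_{U_j^\eps},\qquad e:=e^0+\rho^2(e_{F^\eps}-e_F).
\]
Equation \eqref{eq:linear} holds for $F^\eps$ and $X^\eps$. This gives (4) with $e$ in place of $e^\eps_j$, and $\cR_{X^\eps}(g,e)=0$ for $t\geq1$.

\smallskip\noindent\emph{Step 2: the moments.}
For $q=0,1$, consider the $1$-forms on $\cY$
\[
 \Xi_i^q:=\delta_{q0}\Gamma_i-\int z^qg'(X_i^\eps,\cdot)\,dz.
\]
By \eqref{eq:moments}, they tend to zero smoothly as $\eps\to0$. Since $\vartheta^i(X_l^\eps)=\delta_{il}$ for $i,l\leq2$, the matrix $\Xi_i^q(X_l^\eps)$ is symmetric. Therefore
\[
 \gamma_q:=\Xi_i^q\otimes\vartheta^i+\vartheta^i\otimes\Xi_i^q
 -\Xi_i^q(X_l^\eps)\,\vartheta^i\otimes\vartheta^l
\]
is symmetric and satisfies $\gamma_q(X_i^\eps,\cdot)=\Xi_i^q$. Set
\[
 \bar g:=g+\sum_{q=0}^1\kappa_q(z)\gamma_q,\qquad
 e_j^\eps:=e+\sum_{q=0}^1\kappa_q(z)\Big(\delta_{q0}(2h+c_0)-\int z^qe\,dz\Big).
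\]
These changes are supported in $\{t<-4\}$ and tend to zero with $\eps$. The pair $(\bar g,e_j^\eps)$ satisfies \eqref{eq:moments} exactly, with $X^\eps$ in place of $X$. In particular, (3) holds.

\smallskip\noindent\emph{Step 3: the remaining error.}
By \eqref{eq:planar},
\[
 \cL_{X_i^\eps}\Gamma_i
 =2\eps\eta^{-1}(\partial_iJ_{ai})\,d\psi_a+2J_{ai}\,d(\partial_i\Theta_a)=d(2h+c_0).
\]
Thus $(\bar g,e_j^\eps)$ satisfies \eqref{eq:moment-hyp}. Lemma~\ref{lem:vertical}, applied in $\{|z|\leq h+1\}$, gives a tensor $\gamma$, and we put $\gamma_j^\eps:=\bar g-g+\gamma$. This proves (1). As $\eps\to0$, the form $\cR_{X^\eps}(\bar g,e_j^\eps)$ converges smoothly to $\iota_j^*\cR_X(g^0,e^0)=0$. Hence $\gamma\to0$ by \eqref{eq:vertical-formula}, which proves (2).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We now choose the $\eps_j$, construct the potential, and compute the limiting measures.

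\subsection{One embedding for the whole sequence}

Let $C_0\subset O\cap\{t<3\}$ be a compact neighborhood of $\cK_1$. Choose tubular neighborhoods $\cT_j\subset\{|\lambda-1/j|<1/(4j^2)\}$ of $\iota_j(Z)$, with projections $\pi_j:\cT_j\to Z$, so thin that $\pi_j^{-1}\{t\leq1\}\subset C_0$. They are pairwise disjoint. Write $Z_j:=\iota_j(Z)\cap\{t\leq8\}$, and choose $b_j\in C_c^\infty(\cT_j\cap O)$ equal to $1$ near $Z_j$. Extend the fields $\partial_{y_i}$ from $\iota_j(Z)$ to fields $Y_{ji}$ on $\cT_j$. Given a sequence $(\eps_j)$, put $\widetilde X_3:=X_3$ and
\begin{equation}\label{eq:sums}
\begin{aligned}
 U&:=U^0+\sum_jb_j\pi_j^*(U_j^{\eps_j}-\iota_j^*U^0),&
 \gamma&:=\sum_jb_j\pi_j^*\gamma_j^{\eps_j},\\
 e&:=e^0+\sum_jb_j\pi_j^*(e_j^{\eps_j}-\iota_j^*e^0),&
 \widetilde X_i&:=X_i+\sum_j\eps_jb_jY_{ji}.
\end{aligned}
\end{equation}
On $\cT_j\cap O$, the form
\[
 \omega:=\cR_{\widetilde X}(g_U+\gamma,e)-\cR_X(g^0,e^0)
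\]
depends only on $\eps_j$, and it tends to zero smoothly as $\eps_j\to0$. Its pullback to $Z_j$ vanishes by Propositions~\ref{prop:frozen} and~\ref{prop:exact}. Let $\phi_j$ be $b_j$ times the fibrewise linear function on $\cT_j$ given by the restriction of $\omega$ to the normal spaces of $\iota_j(Z)$. Then $\phi_j=0$ on $\cK$, and $d\phi_j=\omega$ at every point of $Z_j$.

Let $\tau>0$. Choose $\eps_j\downarrow0$ so fast that $\phi_j$ and the $j$th terms of the sums in \eqref{eq:sums} have $C^{j+3}$ norm less than $2^{-j}\tau$. By Proposition~\ref{prop:exact}(4), we may also require
\begin{equation}\label{eq:concentration}
 \sup_{\pm z\geq1/(j\eps_j)}|U_j^{\eps_j}-\sigma_\pm|\leq\frac1j,\qquad
 \sup_\cY\int_{|z|\geq1/(j\eps_j)}e_j^{\eps_j}\,dz\leq\frac1j.
\end{equation}
All the sums then converge in $C^\infty$. Let $\phi^0$ be a function that removes $\cR_X(g^0,e^0)$, and put $\phi:=\phi^0+\sum_j\phi_j$. We obtain $\phi=0$ on $\cK$, and
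\begin{equation}\label{eq:ambient}
 \cR_{\widetilde X}(g_U+\gamma,e+\phi)=0\quad\text{in }T_P^*\cM
 \text{ for every }P\in\bigcup_jZ_j.
\end{equation}

For small $\tau$, Lemma~\ref{lem:perturb} applies in $O\cap\{t<3\}$. It gives a map $\widetilde U=(U+U',U''):O\to\R^k$ with $g_{\widetilde U}=g_U+\gamma$, which equals $(U,0)$ for $t\geq3$. Extend $\sigma_\pm$ by zeros, and extend $Q_\pm$ by adding half the squared norm of the new components.

As $\tau\to0$, the block $U+U'$ can be taken arbitrarily $C^1$-close to $U^0$. We fix $\tau$ so small that $\widetilde U$ embeds a neighborhood $O'$ of $\cK_8$, that
\[
 v:=e+\phi-\frac12\sum_{i=1}^3(g_U+\gamma)(\widetilde X_i,\widetilde X_i)
\]
is positive on $\cK_8$, and that $\mathsf d(u):=\dist(u,\{\sigma_+,\sigma_-\})$ satisfies
\begin{equation}\label{eq:distance}
 \mathsf d(\widetilde U)>\tfrac12\rho N(3)\ \text{ on }\cK_3,\qquad
 \tfrac12\rho N(t)<\mathsf d(\widetilde U)<2\rho N(t)\ \text{ on }\cK_8\cap\{t\geq3\}.
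\end{equation}
To see that the last requirement can be met, note that \eqref{eq:distance} holds for $U^0$. This follows from \eqref{eq:tail-embedding} where $t\geq-2$, and from $|(\rho\chi\Phi,\chi G)|=1$ where $t\leq-2$. The block $U''$ can only increase $\mathsf d$, and it vanishes for $t\geq3$.

By \eqref{eq:R-map} and \eqref{eq:ambient},
\begin{equation}\label{eq:tangential}
 \Delta_{\widetilde X}\widetilde U\cdot d\widetilde U=dv
 \quad\text{in }T_P^*\cM\text{ for every }P\in\bigcup_jZ_j.
\end{equation}

\subsection{Construction of the potential}

Define $\mathbf u_j:Z\to\R^k$ as $\widetilde U\circ\iota_j$ for $t\leq8$, and as $(U_j^{\eps_j},0)$ for $t\geq3$. The two definitions agree on the overlap. We look for $V$ such that, on $Z$ and for every $j$,
\begin{equation}\label{eq:jet}
 V(\mathbf u_j)=e_j^{\eps_j}-\frac12\sum_{i=1}^3|X_i^{\eps_j}\mathbf u_j|^2,
 \qquad \nabla V(\mathbf u_j)=\Delta_{X^{\eps_j}}\mathbf u_j.
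\end{equation}

On $\{\pm z\geq h_j+8\}$, the function $f:=|\mathbf u_j-\sigma_\pm|^2$ satisfies $\Delta_{X^{\eps_j}}f\geq2f$ and tends to zero at infinity. It therefore attains its maximum at $t=8$. Together with \eqref{eq:distance} and $2N(t+1)<N(t)$, this gives, for $R_m:=\rho N(m)$,
\begin{equation}\label{eq:levels}
\begin{aligned}
 t\leq3&\ \Rightarrow\ \mathsf d(\mathbf u_j)>R_4,&\qquad
 t\geq5&\ \Rightarrow\ \mathsf d(\mathbf u_j)<2R_5<R_4,\\
 t\geq7&\ \Rightarrow\ \mathsf d(\mathbf u_j)<R_6,&
 \mathsf d&>R_6\ \text{ on }\widetilde U(\cK_5).
\end{aligned}
\end{equation}
In particular, the closure $\mathcal I$ of $\bigcup_j\mathbf u_j(Z)$ is a compact subset of $\widetilde U(\cK_5)\cup\{\mathsf d\leq2R_5\}$. It contains $\sigma_\pm$.

On a tubular neighborhood of the submanifold $\widetilde U(O')\subset\R^k$, define
\[
 V_0\big(\widetilde U(P)+\mathbf n\big):=v(P)+\mathbf n\cdot\Delta_{\widetilde X}\widetilde U(P),
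 \qquad \mathbf n\perp d\widetilde U(T_P\cM).
\]
By \eqref{eq:tangential}, $V_0$ satisfies \eqref{eq:jet} wherever $t\leq8$. By Proposition~\ref{prop:exact}(4), $Q_\pm$ satisfies \eqref{eq:jet} wherever $t\geq3$ and $\pm z>0$.

Let $D_0$ be a bounded open neighborhood of $\widetilde U(\cK_5)$ on which $V_0$ is defined and positive and $\mathsf d>R_6$. Let $D_\pm$ be the open ball of radius $R_4<1$ about $\sigma_\pm$, and let $D_\infty:=\R^k\setminus\mathcal I$. These four sets cover $\R^k$. With a subordinate smooth partition of unity $(\mathsf b_0,\mathsf b_+,\mathsf b_-,\mathsf b_\infty)$, set
\[
 V(u):=\mathsf b_0V_0+\mathsf b_+Q_++\mathsf b_-Q_-+\mathsf b_\infty(1+|u|^2).
\]
If $\mathbf u_j(P)\in D_0$, then $t(P)<7$ by \eqref{eq:levels}. If $\mathbf u_j(P)\in D_\pm$, then $t(P)>3$, and the first component shows that $\pm z>0$. Hence all the local potentials that enter at $\mathbf u_j(P)$ have the value and gradient prescribed in \eqref{eq:jet}. So $V$ satisfies \eqref{eq:jet}.

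The function $V$ is smooth, and it is positive outside $\{\sigma_+,\sigma_-\}$. It equals $Q_\pm$ near $\sigma_\pm$, and $1+|u|^2$ outside a compact set. Thus it satisfies Assumption~\ref{assum:V}.

\subsection{The solutions and their energy}

For $x\in\R^n$, write $x':=(x_1,x_2)$ and define
\[
 u_j(x):=\mathbf u_j\Big(x',\ \frac\eta{\eps_j}\Theta_{j,1}(x')\,\mathbf e_+,\
 \frac\eta{\eps_j}\Theta_{j,2}(x')\,\mathbf e_+,\ \frac{x_3}{\eps_j}\Big).
\]
These maps take values in $\mathcal I$. Under this substitution, $\eps_j\partial_{x_i}$ corresponds to $X_i^{\eps_j}$ for $i=1,2,3$. By \eqref{eq:jet}, $u_j$ solves \eqref{eq:system}, and its energy density is $\eps_j^{-1}e_j^{\eps_j}$. Proposition~\ref{prop:exact}(3) now gives the exact identity
\[
 \int_\R e_{\eps_j}(u_j)\,dx_3=2h_j(x')+c_0.
\]
Since $h_j\to h_\star$ in $L^1(\T)$, this proves assertion (1) of Theorem~\ref{thm:main}. The estimates \eqref{eq:concentration} give (2), and they show that the part of this integral over $|x_3|\geq1/j$ is at most $1/j$. Hence
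\[
 \nu_\star=(2h_\star+c_0)\,\cH^{n-1}\llcorner\{x_3=0\},
\]
which is (3) by Lemma~\ref{lem:planar}(2). For $r\leq1$, it follows that $\nu_\star(B_r)$ is comparable to $r^{n-1-\alpha}=r^{n-2+\delta}$. Pass to a subsequence along which $\zeta_j$ converges. Assertion (4) then follows from $\zeta_\star\leq\nu_\star$ and Proposition~\ref{prop:upper}, whose proof below is independent of the construction.\qed

\subsection{The optimal exponent}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Interior estimates give $\eps_j|\nabla u_j|\leq C(V,n,L)$ at distance at least $\eps_j$ from $\partial\Omega$. Near the wells, $D^2V\geq cI$. Where $u_j$ is away from the wells, $V(u_j)\geq c$, so $\eps_j|\nabla u_j|^2\leq C\eps_j^{-1}V(u_j)$. In both cases, after changing the constants,
\[
 \eps_j\Delta\big(V(u_j)\big)\geq\eps_j\sum_{i=1}^nD^2V(u_j)[\partial_iu_j,\partial_iu_j]
 \geq c\,e_{\eps_j}(u_j)-C\eps_j^{-1}V(u_j).
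\]
The left side is $\eps_j^2\Delta\zeta_j$, which tends to zero in distributions. Hence $2\zeta_\star\geq\delta_V\nu_\star$ with $\delta_V:=2c/C$.

The rest is the argument of \cite{Alikakos2011}. We have $T_\eps\leq e_\eps I_n$ and $\tr T_\eps=(n-2)e_\eps+2V/\eps$. Take $x=0$. Let $b\geq0$ be a smooth non-increasing function that equals $1$ near $0$ and vanishes on $[1,\infty)$, and put $I(r):=\int b(|x|/r)\,d\nu_\star$. Testing \eqref{eq:stress} with $b(|x|/r)x$ and letting $j\to\infty$ gives
\[
 rI'(r)\geq(n-2+\delta_V)I(r).
\]
Integrate this inequality, and let $b$ increase to the indicator of $[0,1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} with $0<\delta<\min\{1,\mu-n+2\}$. Given $C$, choose $r_0\in(0,1)$ such that $r_0^{-\mu}\zeta_\star(B_{r_0})>C\nu_\star(B_1)$. Spheres are $\nu_\star$-null, so $r_0^{-\mu}\zeta_j(B_{r_0})>C\nu_j(B_1)$ for large $j$. Since $\zeta_j\leq\nu_j$, both assertions follow with $u(x):=u_j(\eps_jx)$, $r:=r_0/\eps_j$ and $R:=1/\eps_j$.
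\end{proof}

\end{document}
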